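\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{fct}[thm]{Fact}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HC}{\mathrm{HC}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\Pow}{\mathcal{P}}
\newcommand{\res}{\mathord{\upharpoonright}}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\title{A converse to Woodin's absoluteness theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a set $B\subseteq H_{\omega_1}$ \emph{generically absolute} if $\langle H_{\omega_1},\in,B\rangle$ has an elementary extension to the $H_{\omega_1}$ of every $\omega_1$-preserving forcing extension. Call an inner model containing the reals generically absolute if all its subsets of $H_{\omega_1}$ are. Assume a proper class of Woodin cardinals. Woodin showed that if $A$ is universally Baire, then $L(A,\R)$ is a generically absolute model of $\AD^+$. We prove the converse, with no need to assume determinacy: for any set of ordinals $S$, if $L(S,\R)$ is generically absolute, then all its sets of reals are universally Baire. In particular, a generically absolute model of $\AD^+$ contains only universally Baire sets of reals. The proof uses no fine structure. It rests on a $\ZFC$ reflection theorem, obtained by coding along a tree.
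\end{abstract}

\maketitle

\section{Introduction}

A principle of generic absoluteness says that forcing cannot change the truth of statements of a certain kind. For statements about $\HC=H_{\omega_1}$, the standard way to prove such a principle is to show that the sets involved are universally Baire. We are concerned with whether this is the only way. We use the following weak form of absoluteness.

\begin{dfn}\label{ga}
A set $B\subseteq\HC$ is \emph{generically absolute} if in every set-generic extension $V[G]$ which preserves $\omega_1$ there is a set $B'$ such that
\[
\langle \HC,\in,B\rangle\prec\langle \HC^{V[G]},\in,B'\rangle .
\]
An inner model $M$ of $\ZF$ containing all the reals is \emph{generically absolute} if every subset of $\HC$ in $M$ is generically absolute.
\end{dfn}

Only one forcing step is involved, $\omega_1$ is not collapsed, and $B'$ need not be definable. For example, $M$ is generically absolute if in each such $V[G]$ it embeds elementarily into a transitive model containing the reals of $V[G]$. The empty set is generically absolute exactly if projective absoluteness holds for $\omega_1$-preserving forcing.

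Woodin proved that, given a proper class of Woodin cardinals, $L(A,\R)$ is a generically absolute model of $\AD^+$ for every universally Baire set $A$ (see \cite{larson_tower,steel_dmt}). It is a guiding idea of the subject that universally Baire sets account for all absoluteness of this kind; see the discussion in \cite{muller_sargsyan}. The general tool for passing from absoluteness to trees is Woodin's Tree Production Lemma \cite{steel_dmt}. Besides absoluteness, it assumes that stationary tower ultrapowers compute the set in question correctly, and this has to be verified from the particular definition. Implications from absoluteness alone are known for the particular classes in the first three columns below.
\begin{center}
\small
\begin{tabular}{ c | c | c | c }
$\mathbf{\Sigma}^1_2$ sets & $L(\R)$ & $(\mathbf{\Sigma}^2_1)^{\mathrm{uB}_\lambda}$ sets & any $L(S,\R)$, \\
 & & & any model of $\AD^+$ \\ \hline
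Feng, Magidor, & Steel, Woodin & Wilson \cite{wilson}, & Theorem \ref{main}\\
Woodin \cite{fmw} & \cite{steel_core} & after a small forcing &
\end{tabular}
\end{center}
The first two are theorems of $\ZFC$ and use core model theory. The third assumes a measurable limit of Woodin cardinals. We prove the last.

\begin{thm}\label{main}
Assume there is a proper class of Woodin cardinals. Let $M$ be a generically absolute inner model and let $S\in M$ be a set of ordinals. Then every set of reals in $L(S,\R)$ is universally Baire, and $L(S,\R)\vDash\AD^+$. In particular, every set which is $\infty$-Borel in $M$ is universally Baire.
\end{thm}

Every set of reals lies in $L(S,\R)$ for some set of ordinals $S$. So the theorem characterizes the universally Baire sets in terms of absoluteness alone.

\begin{cor}\label{equivalence}
Assume there is a proper class of Woodin cardinals. For $A\subseteq\R$ the following are equivalent.
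\begin{enumerate}
\item $A$ is universally Baire.
\item $A$ belongs to a generically absolute inner model of $\AD^+$.
\item $A$ belongs to a generically absolute model of the form $L(S,\R)$, where $S$ is a set of ordinals.
\end{enumerate}
\end{cor}

Thus the universally Baire sets form the largest pointclass that can be reached by generically absolute models of $\AD^+$. In section \ref{applications} we give two applications. First, the absoluteness clause of Woodin's Sealing axiom implies its other clause. Second, if there are infinitely many measurable cardinals, then every generically absolute subset of $\omega_1$ is constructible from a real.

Our starting point is \cite{schrittesser}, where it is shown that if $\Sigma^1_3$-absoluteness for ccc forcing holds and $\omega_1$ is inaccessible to reals, then $\omega_1$ has a reflection property in $L$. There, a failure of reflection is turned into an Aronszajn tree by means of Skolem hulls in $L$, and the tree is used to code, following Harrington and Shelah \cite{harrington_shelah}. In section \ref{coding} we show that neither $L$ nor any condensation is needed for this: a definable set which is missing from a countable model is enough. In section \ref{stable} we diagonalize to get a countable model all of whose end extensions compute a given predicate correctly. Trees are then produced by genericity iterations, as in Steel \cite{steel_free} (see also \cite{koschat}).

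We should say what is not proved. We do not know if every single generically absolute set is universally Baire, with no assumption about $\infty$-Borel codes. Nor do we settle, in $\ZFC$, whether projective absoluteness makes all projective sets universally Baire (see \cite{fmw,wilson,muller_schlicht}).

\section{Notation, Facts, Definitions}\label{facts}

We work in $\ZFC$. Reals are subsets of $\omega$, and ``definable'' allows parameters. If $N$ is an elementary submodel of a transitive set, $\pi_N\colon N\to\bar N$ is its transitive collapse. A set which is definable over $\langle\HC,\in,B\rangle$ for a generically absolute $B$ is itself generically absolute. A finite tuple of subsets of $\HC$ is treated as a single subset.

A \emph{code} is a formula built from atomic formulas ``$n\in x$'' by negation and wellordered disjunction, where $n\in\omega$ and $x$ comes from a finite list of real variables. We identify a code $c$ with a set of ordinals and write $[c]$ for the set it defines. Satisfaction of a code is absolute between transitive models. A set is \emph{$\infty$-Borel in $M$} if it is $[c]$ for some $c\in M$. If $T$ is a set of ordinals, a code for $\{x : L_\eta[T,x]\vDash\phi\}$ can be computed uniformly from $T$, $\eta$, $\phi$ and the ordinal parameters of $\phi$. By reflection, $\{x: L[T,x]\vDash\phi\}$ is $\infty$-Borel in every inner model containing $T$ and the reals. The axiom $\AD^+$ includes the assertion that all sets of reals are $\infty$-Borel, and it passes to transitive models of $\ZF$ containing the reals. See \cite{larson_ad} for these facts.

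A set $A\subseteq\R$ is \emph{${<}\kappa$-universally Baire} if it is the projection of a tree which has a complementing tree in all extensions by posets of size less than $\kappa$. It is \emph{universally Baire} if this holds for all $\kappa$. In that case $A_G$ denotes its reinterpretation in $V[G]$.

\begin{fct}[Martin, Solovay, Steel, Woodin; see \cite{larson_tower,steel_dmt,steel_free}]\label{ub}\
\begin{enumerate}
\item Suppose $W\subseteq\R$ is $\kappa$-homogeneously Suslin and $R\subseteq\R^2$ is analytic. Then $\{x:\exists w\in W\ (w,x)\in R\}$ is $\kappa$-weakly homogeneously Suslin, and hence ${<}\kappa$-universally Baire.
\item Suppose there is a proper class of Woodin cardinals and $A$ is universally Baire. Then $L(A,\R)\vDash\AD^+$, all sets of reals in $L(A,\R)$ are universally Baire, and $\langle\HC,\in,A\rangle\prec\langle\HC^{V[G]},\in,A_G\rangle$ for every set-generic $G$.
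\end{enumerate}
\end{fct}

Whenever we write $V_\theta$ with $\theta$ ``large'', it satisfies a sufficiently large fragment of $\ZFC$.

\begin{fct}\label{iter}
Let $P$ be countable and transitive, let $\pi\colon P\to V_\theta$ be elementary with $\theta$ large, and let $\mu\in P$ be an ordinal. Let $\mathcal W$ be the set of $2^\omega$-closed iteration trees $\mathcal T$ on $P$ of length $\omega+1$, with all critical points above $\mu$, such that the last model of the copy $\pi\mathcal T$ is wellfounded. Write $i^{\mathcal T}\colon P\to P^{\mathcal T}$ for the embedding into the last model of $\mathcal T$.
\begin{enumerate}
\item Coded as a set of reals, $\mathcal W$ is $\pi(\mu)$-homogeneously Suslin (Wind\ss us; see \cite[Lemma 1.1]{steel_free}).
\item If $\delta>\mu$ is Woodin in $P$, then for every real $x$ there are $\mathcal T\in\mathcal W$ and a $\Col(\omega,i^{\mathcal T}(\delta))$-generic $g$ over $P^{\mathcal T}$ with $x\in P^{\mathcal T}[g]$. (This is Neeman's genericity theorem \cite[\S7]{neeman}, together with the existence of wellfounded branches \cite{martin_steel}; see \cite{steel_free}.)
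\item For each $\mathcal T\in\mathcal W$ there is an elementary $\rho\colon P^{\mathcal T}\to V_\theta$ with $\rho\circ i^{\mathcal T}=\pi$.
\end{enumerate}
\end{fct}

We recall the reason for (3). Let $j$ be the branch embedding of $\pi\mathcal T$. The copy map embeds $P^{\mathcal T}$ into $j(V_\theta)$, and its composition with $i^{\mathcal T}$ is $j(\pi)$. By absoluteness of wellfoundedness, such a map exists in the last model of $\pi\mathcal T$. Now pull back by $j$, which fixes $P^{\mathcal T}$ and $i^{\mathcal T}$.

For a real $d$ and $n\in\omega$, let $u(d,n)\subseteq\omega$ be the set of integers coding a triple $(n,k,d\cap k)$ with $k\in\omega$. These sets are infinite and pairwise almost disjoint.

\begin{fct}\label{forcing}\
\begin{enumerate}
\item (Jensen, Solovay \cite{jensen_solovay}.) Let $U_0\subseteq U$ be families of sets of the form $u(d,n)$. There is a ccc poset contained in $\HC$ which adds a real $r$ such that, for $u\in U$, the set $r\cap u$ is finite iff $u\in U_0$. Whether a condition lies in the generic filter is arithmetic in $r$ and the condition.
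\item (Baumgartner, Malitz, Reinhardt \cite{bmr}.) If a tree $T$ has no uncountable chain, then a ccc poset of size at most $|T|+\aleph_0$ adds a function $f\colon T\to\omega$ which is injective on chains.
\item (Mitchell, Hamkins \cite{hamkins}.) Let $V_1$ be obtained by adding a Cohen real and then forcing with a $\sigma$-closed poset. Suppose $e\in V_1$ is a subset of $V$, and $e\cap a\in V$ for every $a$ which is countable in $V$. Then $e\in V$.
\item (Baumgartner, Harrington, Kleinberg \cite{bhk}.) One can force a club through any stationary subset of $\omega_1$ without adding reals.
\end{enumerate}
\end{fct}

\section{Coding using a set missing from a countable model}\label{coding}

This section uses no large cardinals. We first note that absoluteness in our sense already includes a strong form of ``$\omega_1$ is inaccessible to reals''.

\begin{lem}\label{nosequence}
If $B$ is generically absolute, then no injection of $\omega_1$ into the reals is definable over $\langle\HC,\in,B\rangle$.
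\end{lem}

\begin{proof}
Suppose $(d_\alpha)_{\alpha<\omega_1}$ is such an injection, and let $u_\alpha=u(d_\alpha,0)$. By elementarity, its definition gives the same sequence in every $\omega_1$-preserving extension, when $B$ is replaced by $B'$. Let $\Psi(r)$ say:
\[
\text{every real lies in } L_\gamma[r,\{\alpha<\gamma: r\cap u_\alpha\text{ is finite}\}]\text{ for some }\gamma<\omega_1.
\]
Force with $\Col(\omega_1,\R)$, and pick $Y\subseteq\omega_1$ with $\HC=L_{\omega_1}[Y]$. Then use Fact \ref{forcing}(1) to add $r$ such that $r\cap u_\alpha$ is finite iff $\alpha\in Y$. Every real of the final model has a name in $L_{\omega_1}[Y]$, and this name can be evaluated from $r$. So $\Psi(r)$ holds there. By elementarity, $\Psi(r_0)$ holds in $V$ for some $r_0$. By elementarity again, $\Psi(r_0)$ holds after adding a Cohen real. Then the Cohen real lies in $V$, which is absurd.
\end{proof}

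\begin{thm}\label{reflection}
Let $B$ be generically absolute. Let $F$ be a function definable over $\langle\HC,\in,B\rangle$ which assigns to each transitive $a\in\HC$ a countable set $F(a)\subseteq\Pow(a)$. Let $X$ be a transitive set, and let $\chi>\omega_1$ be regular with $\Pow(X)\in H_\chi$. Then for club many countable $N\prec H_\chi$ we have $X\in N$ and
\[
F(\pi_N(X))\subseteq\bar N .
\]
\end{thm}

\begin{proof}
If $X$ is countable this is clear, so assume it is not. Suppose there is a stationary set $\mathcal S$ of models $N$ with $X\in N$ such that some $t_N\in F(\pi_N(X))$ is missing from $\bar N$. We force a counterexample to Lemma \ref{nosequence}.

\smallskip
\emph{The tree.} Add a Cohen real, then force with $\Col(\omega_1,\Pow(X)^V)$, and call the result $V_1$. It satisfies CH. Fix a bijection $h\colon\omega_1\to X$ in $V_1$. For $e\subseteq X$, let $b_e\colon\omega_1\to2$ be the characteristic function of $h^{-1}[e]$. Let
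\[
T=\{b_e\res\xi : e\in\Pow(X)^V,\ \xi<\omega_1\},
\]
ordered by inclusion, and list the functions $b_e$ with $e\in\Pow(X)^V$ as $(b^j)_{j<\omega_1}$.

Every cofinal branch of $T$ in $V_1$ is some $b^j$. Indeed, such a branch is $b_e$ for some $e\subseteq X$ in $V_1$. If $a$ is countable in $V$, then $a\cap X\subseteq h[\xi]$ for some $\xi<\omega_1$, so $e\cap a=e'\cap a$ for some $e'\in V$. Hence $e\in V$ by Fact \ref{forcing}(3).

We discard these branches by a device of Baumgartner \cite{baumgartner}. For $s\in T$, let $j(s)$ be the least $j$ with $s\subseteq b^j$. This function is nondecreasing along $T$. Put
\[
T^*=\{s\in T: j(s\res\xi)<j(s)\text{ for all }\xi<\dom(s)\}.
\]
The function $j(\cdot)$ is strictly increasing on chains of $T^*$, and it is bounded by $k$ along $b^k$. So $T^*$ has no uncountable chain. By Fact \ref{forcing}(2), pass to a ccc extension $V_2$, still satisfying CH, in which there is $f\colon T^*\to\omega$ injective on chains.

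\smallskip
\emph{New reals at stationarily many places.} Work in $V_2$. Fix a bijection $w\colon\omega_1\to\HC$, and let $\varepsilon=\{(\xi,\eta):h(\xi)\in h(\eta)\}$. For club many $\alpha$, the set $w[\alpha]$ is transitive, is closed under pairing and has ordinal height $\alpha$. For these $\alpha$ let
\[
\mathfrak A_\alpha=\langle w[\alpha],\in,\ w\res\alpha,\ \varepsilon\cap\alpha^2,\ f\cap w[\alpha]\rangle .
\]
Suppose in addition that $\langle\alpha,\varepsilon\cap\alpha^2\rangle$ is extensional and that its transitive collapse $a_\alpha$ lies in $V$. For $t\subseteq a_\alpha$, let $t^*\subseteq\alpha$ be the preimage of $t$ under the collapse. Let $R_\alpha$ be the set of reals which are not in $w[\alpha]$, but are definable over $\langle\mathfrak A_\alpha,t^*\rangle$ for some $t\in F(a_\alpha)$. This is a countable set, and it is computed from $\mathfrak A_\alpha$ and $F(a_\alpha)$ in an absolute way. Call $\alpha$ \emph{good} if $R_\alpha$ is defined and nonempty.

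We claim that the good ordinals form a stationary set. Since $V_2$ is a proper extension of $V$, the set $\mathcal S$ is still stationary. So, given a club in $\omega_1$, there is a countable elementary submodel $N^*$ of some large $H_\vartheta^{V_2}$ which contains this club and all the objects above, and is such that $N=N^*\cap H_\chi^V\in\mathcal S$. Let $\alpha=N^*\cap\omega_1$. We show that $\alpha$ is good.

We have $w[\alpha]=N^*\cap\HC$ and $h[\alpha]=N\cap X$, so $a_\alpha=\pi_N(X)\in V$. Let $t=t_N$ and $e=\{x\in N\cap X:\pi_N(x)\in t\}$. Then $e\in V$, and $b=b_e\res\alpha\in T$ is the characteristic function of $t^*$. There are two cases.

Suppose first that $b\res\xi\notin N^*$ for some $\xi<\alpha$. Composing $b\res\xi$ with a bijection $\omega\to\xi$ from $N^*$ gives a member of $R_\alpha$.

Now suppose $b\res\xi\in N^*$ for all $\xi<\alpha$. Then $j(b\res\xi)<\alpha$ for all $\xi<\alpha$. If these values were eventually equal to some $k$, we would have $b=b^k\res\alpha$ with $b^k\in N^*$. Then $b^k=b_{e'}$ for some $e'\in N^*\cap\Pow(X)^V\subseteq N$, and $\pi_N(e')=t$. This contradicts $t\notin\bar N$. So for each $\xi_0<\alpha$ there is a least $\xi<\alpha$ with $j(b\res\xi)>j(b\res\xi_0)$, and for this $\xi$ we have $b\res\xi\in T^*$. Thus
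\[
K=\{\xi<\alpha: b\res\xi\in T^*\}
\]
is cofinal in $\alpha$, and $\xi\mapsto f(b\res\xi)$ is an injection of $K$ into $\omega$. For $\xi<\alpha$, let $k_\xi$ be the first surjection $\omega\to\xi+1$ listed by $w$. It is listed before stage $\alpha$. The assignment
\[
(f(b\res\xi),m)\mapsto k_\xi(m)\qquad(\xi\in K,\ m\in\omega)
\]
is a partial map from $\omega^2$ onto $\alpha$, definable over $\langle\mathfrak A_\alpha,t^*\rangle$. It induces a prewellordering of length $\alpha$. The real coding this prewellordering is not in $N^*$, so it belongs to $R_\alpha$. This proves the claim.

\smallskip
\emph{The coding.} By Fact \ref{forcing}(4), add a club $C$ of good ordinals without adding reals. Thinning $C$, we may assume that $R_\beta\subseteq w[\alpha]$ whenever $\beta<\alpha$ are in $C$. So the sets $R_\alpha$, for $\alpha\in C$, are pairwise disjoint. For $\alpha\in C$, let $z_\alpha$ be a real coding $\mathfrak A_{\alpha'}$, where $\alpha'$ is the next element of $C$. By Fact \ref{forcing}(1), add a real $r$ such that
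\[
z_\alpha=\{n: r\cap u(d,n)\text{ is finite}\}\qquad\text{for all }\alpha\in C\text{ and }d\in R_\alpha .
\]
The resulting model $V_3$ is an $\omega_1$-preserving set-generic extension of $V$. Let $B'\in V_3$ be as in Definition \ref{ga}. By elementarity, the function $F'$ given by the definition of $F$ over $\langle\HC^{V_3},\in,B'\rangle$ extends $F$.

Over this structure we can define $(\mathfrak A_\alpha)_{\alpha\in C}$ by recursion, from the parameters $r$ and $\mathfrak A_{\min C}$. At limit stages, take unions. Given $\mathfrak A_\alpha$, compute $a_\alpha$, then $F'(a_\alpha)=F(a_\alpha)$, and then $R_\alpha$. Any member of $R_\alpha$ together with $r$ yields $z_\alpha$, and hence the next structure. Each proper initial segment of this recursion is hereditarily countable, so it can be carried out in $\langle\HC^{V_3},\in,B'\rangle$.

Therefore $w$ is definable over this structure, and so is an injection of $\omega_1$ into the reals. That a given formula defines such an injection from some parameters is a first-order statement. So it holds in $\langle\HC,\in,B\rangle$, contradicting Lemma \ref{nosequence}.
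\end{proof}

\section{Stable submodels}\label{stable}

Suppose $E\subseteq\HC$ is generically absolute. By Theorem \ref{reflection}, the trace of $E$ on the collapse of $V_\lambda$ is usually the image of some element of the model. That element may vary with the model. We now find a model for which it no longer varies in end extensions.

\begin{lem}\label{stablelemma}
Let $B$ and $F$ be as in Theorem \ref{reflection}, and let $E\subseteq\HC$ be such that $E\cap a\in F(a)$ for all transitive $a\in\HC$. Let $\lambda$ be a limit ordinal, $\kappa<\lambda$, and $\theta$ large. Then there are a countable $N\prec V_\theta$ with $V_\lambda\in N$, an ordinal $\gamma\in N$ with $\kappa<\gamma<\lambda$, and a set $e\subseteq V_\lambda$ in $N$, with the following property. Whenever $N'\prec V_\theta$ is countable, $N\subseteq N'$ and $N'\cap V_\gamma=N\cap V_\gamma$,
\begin{enumerate}
\item $F(\pi_{N'}(V_\lambda))\subseteq\bar N'$, and
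\item $\pi_{N'}(e)=E\cap\pi_{N'}(V_\lambda)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\mathcal C\subseteq[H_\chi]^{\omega}$ be the club given by Theorem \ref{reflection} for $X=V_\lambda$. Consider only countable $N\prec V_\theta$ containing $\kappa$, $V_\lambda$, $H_\chi$ and $\mathcal C$. For these, $N\cap H_\chi\in\mathcal C$, and $\pi_N$ extends $\pi_{N\cap H_\chi}$. So all of them satisfy (1). In particular, each contains some $e\subseteq V_\lambda$ which is \emph{correct for $N$}, meaning that
\[
x\in e\iff\pi_N(x)\in E\qquad\text{for all }x\in N\cap V_\lambda .
\]
Condition (2) says that $e$ is correct for $N'$.

Suppose no $N,\gamma,e$ are as required. We build models $N_0\subseteq N_1\subseteq\cdots$ and ordinals $\kappa<\gamma_0<\gamma_1<\cdots<\lambda$ with $\gamma_k\in N_k$. At stage $k$, bookkeeping provides a set $e_k\subseteq V_\lambda$ in $N_k$, in such a way that every subset of $V_\lambda$ in $N_\omega=\bigcup_k N_k$ is some $e_k$. By assumption there is $N_{k+1}\supseteq N_k$ with $N_{k+1}\cap V_{\gamma_k}=N_k\cap V_{\gamma_k}$ for which $e_k$ is not correct. Let $x_k\in N_{k+1}\cap V_\lambda$ witness this. Choose $\gamma_{k+1}\in N_{k+1}\cap\lambda$ above $\gamma_k$ and above the rank of $x_k$.

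Then $N_\omega\cap V_{\gamma_{k+1}}=N_{k+1}\cap V_{\gamma_{k+1}}$, so $\pi_{N_\omega}(x_k)=\pi_{N_{k+1}}(x_k)$. Hence $e_k$ is not correct for $N_\omega$, for any $k$. But some member of $N_\omega$ is correct for $N_\omega$, a contradiction.
\end{proof}

Next we attach to a code the predicates to which the lemma will be applied. For an infinite ordinal $\delta<\omega_1$, a \emph{name on $\delta$} is a set $\sigma\subseteq\delta^{<\omega}\times\omega$. For $g\in\delta^\omega$ let
\[
\sigma^g=\{n:\exists p\subseteq g\ (p,n)\in\sigma\}.
\]
We regard $\delta^{<\omega}$ as the poset $\Col(\omega,\delta)$.

\begin{dfn}
Let $c$ be a code with one real variable.
\begin{itemize}
\item $E_c$ is the set of $(\delta,\sigma,p)$ such that $\sigma$ is a name on $\delta<\omega_1$, and $p\in\delta^{<\omega}$ forces over $L[c,\sigma]$ that $\sigma^{\dot g}$ satisfies $c$.
\item $W_c$ is the set of $(\delta,\sigma,D,D')$ such that $\sigma$ is a name on $\delta<\omega_1$, the sets $D,D'\subseteq\delta^{<\omega}$ lie in $L[c,\sigma]$, and $D\le D'$ in the canonical wellorder of $L[c,\sigma]$.
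\end{itemize}
\end{dfn}

Both sets are definable from $c$ in any inner model containing $c$ and the reals.

\begin{thm}\label{local}
Let $\lambda$ be a limit of Woodin cardinals, and let $c$ be a code such that $(E_c,W_c)$ is generically absolute. Then $[c]$ is ${<}\lambda$-universally Baire.
\end{thm}

\begin{proof}
Let $B=(E_c,W_c)$. For each name $\sigma$ on $\delta$, only countably many subsets of $\delta^{<\omega}$ lie in $L[c,\sigma]$. Otherwise $W_c$ and an enumeration of $\delta^{<\omega}$ would define an injection of $\omega_1$ into the reals, against Lemma \ref{nosequence}.

For transitive $a\in\HC$, let $F(a)$ consist of $E_c\cap a$ together with all $D\subseteq a$ for which there are $\delta,\sigma\in a$ with $(\delta,\sigma,D,D)\in W_c$. Then $F(a)$ is countable, and $F$ is definable over $\langle\HC,\in,B\rangle$.

Fix $\kappa<\lambda$. Let $N,\gamma,e$ be given by Lemma \ref{stablelemma} for $E=E_c$. By elementarity, $N$ contains a Woodin cardinal $\delta$ with $\gamma<\delta<\lambda$. Put $P=\bar N$ and $\pi=\pi_N^{-1}$, and let $\bar\gamma,\bar\delta,\bar\lambda,\bar e$ be the images of $\gamma,\delta,\lambda,e$ under $\pi_N$. Let $\mathcal W$ be as in Fact \ref{iter}, with $\mu=\bar\gamma$.

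Consider any $\mathcal T\in\mathcal W$. Write $i=i^{\mathcal T}$, and let $\rho\colon P^{\mathcal T}\to V_\theta$ be elementary with $\rho\circ i=\pi$. Let $N'=\ran(\rho)$, so that $N\subseteq N'$ and $\bar N'=P^{\mathcal T}$. The map $i$ fixes $\bar\gamma$ and every member of $V_{\bar\gamma}^P$, and $V_{\bar\gamma}^P=V_{\bar\gamma}^{P^{\mathcal T}}$. Hence $N'\cap V_\gamma=N\cap V_\gamma$. With $a=V_{i(\bar\lambda)}^{P^{\mathcal T}}$, Lemma \ref{stablelemma} gives
\[
F(a)\subseteq P^{\mathcal T}\qquad\text{and}\qquad i(\bar e)=E_c\cap a .
\]
Let $\sigma\in P^{\mathcal T}$ be a name on $i(\bar\delta)$, and let $g$ be $\Col(\omega,i(\bar\delta))$-generic over $P^{\mathcal T}$. Since $\sigma\in a$, the first relation shows that $g$ is generic over $L[c,\sigma]$. The forcing theorem for $L[c,\sigma]$, the absoluteness of satisfaction and the second relation now give
\begin{equation}\label{term}
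\sigma^g\in[c]\iff\exists p\subseteq g\ \ (i(\bar\delta),\sigma,p)\in i(\bar e).
\end{equation}

We claim that a real $x$ is in $[c]$ iff there is $\mathcal T\in\mathcal W$ such that the following holds.
\begin{quote}
$(*)$ There are a $\Col(\omega,i^{\mathcal T}(\bar\delta))$-generic $g$ over $P^{\mathcal T}$, a name $\sigma\in P^{\mathcal T}$ on $i^{\mathcal T}(\bar\delta)$, and $p\subseteq g$, such that $\sigma^g=x$ and $(i^{\mathcal T}(\bar\delta),\sigma,p)\in i^{\mathcal T}(\bar e)$.
\end{quote}
If there is such a $\mathcal T$, then $x\in[c]$ by \eqref{term}. Conversely, let $x\in[c]$. By Fact \ref{iter}(2) there are $\mathcal T\in\mathcal W$ and a generic $g$ with $x\in P^{\mathcal T}[g]$. Then $x=\sigma^g$ for some name $\sigma\in P^{\mathcal T}$, and \eqref{term} provides $p$.

Condition $(*)$ is analytic in $x$ and a real coding $\mathcal T$, and $\mathcal W$ is $\gamma$-homogeneously Suslin. By Fact \ref{ub}(1), $[c]$ is ${<}\gamma$-universally Baire. Since $\gamma>\kappa$ and $\kappa<\lambda$ was arbitrary, we are done.
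\end{proof}

\section{An equivalence}\label{mainsection}

Throughout this section, assume there is a proper class of Woodin cardinals and that $M$ is a generically absolute inner model. By Theorem \ref{local}, every set which is $\infty$-Borel in $M$ is universally Baire, and so is determined. By Lemma \ref{nosequence}, for every set of ordinals $T\in M$ and every $\gamma<\omega_1$, the set $\Pow(\gamma)\cap L[T]$ is countable.

It remains to see that the sets of reals in $L(S,\R)$ are $\infty$-Borel in $M$. Woodin proved this for models of determinacy (see \cite{larson_ad}). We go through his argument, to check that it only needs the determinacy of sets already known to have codes.

\begin{lem}\label{projection}
There is an operation $c\mapsto c^\exists$ on the codes in $M$, definable in $M$, such that $[c^\exists]=\{x:\exists y\ (x,y)\in[c]\}$.
\end{lem}

\begin{proof}
Let $A=\{x:\exists y\ (x,y)\in[c]\}$. For a Turing degree $d$, let $L_d=L[c,z]$, where $z\in d$. Apply Vop\v enka's theorem in $L_d$. It gives a poset $Q_d$ on an ordinal $\gamma_d<\omega_1$, and a set of ordinals $T_d$ coding $c$, $Q_d$ and a $Q_d$-name, such that every real of $L_d$ lies in a $Q_d$-generic extension of $L[T_d]$. These objects are uniformly definable from $c$ in $L_d$. Put
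\[
A_d=\{x: L[T_d,x]\vDash\text{``}\Col(\omega,\gamma_d)\text{ forces that some $(x,y)$ satisfies $c$''}\}.
\]
Generic filters for $\Col(\omega,\gamma_d)$ over $L[T_d,x]$ exist, so $A_d\subseteq A$. Conversely, suppose $(x,y)\in[c]$ and $x,y\in L_d$. Then $y$ lies in a generic extension of $L[T_d,x]$ by a quotient of $Q_d$. This quotient is absorbed by the homogeneous poset $\Col(\omega,\gamma_d)$, so $x\in A_d$. Therefore
\begin{equation}\label{cone}
x\in A\iff x\in A_d\text{ for a cone of }d.
\end{equation}
The statement defining $A_d$ can be evaluated in $L_\eta[T_d,x]$, where $\eta$ is a sufficiently large cardinal of $M$ which depends only on $c$. So $A_d$ has a code $c_d$ that is uniformly definable in $L_d$ from $c$ and $\eta$.

Fix a sufficiently large $n\in\omega$. Call a function $f$ on the degrees \emph{local} if, on a cone, $f(d)$ is defined in $L_d$ by a fixed $\Sigma_n$ formula from $c$, a fixed real and fixed ordinals. Any set of degrees given by a first-order property of such parameters in $L_d$ is $\infty$-Borel in $M$. By Martin's cone theorem, it contains a cone or is disjoint from one. The cone filter is also countably complete. So we can form the ultraproduct of the codes $c_d$, using local functions.

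In detail, let $f$ be local, with $f(d)$ a subformula of $c_d$. We define a code $f^*$, which depends only on the values of $f$ on a cone. One of three cases holds on a cone.
\begin{itemize}
\item $f(d)$ is a fixed atomic formula. Let $f^*$ be that formula.
\item $f(d)=\neg f_0(d)$. Let $f^*=\neg f_0^*$.
\item $f(d)=\bigvee_{\xi<\ell(d)}\phi_{d,\xi}$. Let $f^*$ be the disjunction of the codes $(d\mapsto\phi_{d,\iota(d)})^*$, where $\iota$ ranges over the local functions with $\iota(d)<\ell(d)$, taken modulo cones and ordered by eventual domination.
\end{itemize}
By countable completeness, the order in the last case is a wellorder, and the recursion is wellfounded. It can be carried out in $M$.

By induction, a real $x$ satisfies $f^*$ iff it satisfies $f(d)$ for a cone of $d$. For negations, use the cone theorem. For disjunctions, suppose $x$ satisfies $f(d)$ on a cone, and let $\iota(d)$ be the index of the first disjunct which $x$ satisfies. This $\iota$ is local, with $x$ as an additional parameter. Finally let $c^\exists=(d\mapsto c_d)^*$. By \eqref{cone}, $[c^\exists]=A$.
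\end{proof}

The lemma applies equally when $x$ stands for a finite tuple of reals.

\begin{proof}[Proof of Theorem \ref{main}]
Call a formula an \emph{extended code} if it is built like a code, but may also contain quantifiers over reals. Using Lemma \ref{projection}, recursion in $M$ converts each extended code in $M$ into an equivalent code in $M$.

Every element of $L(S,\R)$ is the value $t(x)$, at some real $x$, of a term $t$ of the usual ramified language, and the terms are wellordered in $L[S]$. By recursion on the ranks of the terms and on formulas, $L[S]$ assigns an extended code to each relation
\[
\{(x_1,\dots,x_k): L_\xi(S,\R)\vDash\phi(t_1(x_1),\dots,t_k(x_k))\}.
\]
Here a quantifier over a level of $L(S,\R)$ becomes a wellordered disjunction over terms followed by a quantifier over reals. Each set of reals in $L(S,\R)$ is a section of such a relation. So it is $\infty$-Borel in $M$, and hence universally Baire by Theorem \ref{local}.

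By Fact \ref{ub}(2), $L(A,\R)\vDash\AD^+$ for every set of reals $A\in L(S,\R)$. It follows that $L(S,\R)\vDash\AD^+$; for ordinal determinacy, the Coding Lemma places each relevant game in one of the models $L(A,\R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{equivalence}]
Assume (1). A subset of $\HC$ in $L(A,\R)$ is definable from the set of reals coding its members, and that set is universally Baire. So by Fact \ref{ub}(2), $L(A,\R)$ is a generically absolute model of $\AD^+$, which gives (2). If $M$ witnesses (2), let $S\in M$ be a code for $A$. Then $A\in L(S,\R)\subseteq M$, which gives (3). Theorem \ref{main} shows that (3) implies (1).
\end{proof}

\section{Two applications}\label{applications}

Write $\Gamma$ for the collection of universally Baire sets. For a set-generic $g$, write $\Gamma_g$ and $\R_g$ for the universally Baire sets and the reals of $V[g]$, and let $\mathcal L_g=\langle L(\Gamma_g,\R_g),\in,\Gamma_g\rangle$. Woodin's Sealing axiom (see \cite{larson_tower,sargsyan_trang}) has two clauses. The first is:
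\begin{itemize}
\item[(a)] For every $g$, $\mathcal L_g\vDash\AD^+$, and every set of reals in $\mathcal L_g$ belongs to $\Gamma_g$.
\end{itemize}
The second asks for elementary embeddings between these structures. It implies:
\begin{itemize}
\item[(b)] For all consecutive generics $g,h$, all formulas $\phi$ and all $A\in\Gamma_g$, we have $\mathcal L_g\vDash\phi(A)$ iff $\mathcal L_{g*h}\vDash\phi(A_h)$.
\end{itemize}

\begin{thm}\label{sealing}
If there is a proper class of Woodin cardinals, then \textup{(b)} implies \textup{(a)}.
\end{thm}

\begin{proof}
Let $H_g$ be the set of elements of $\mathcal L_g$ which are definable there from members of $\Gamma_g$. (Sharps exist, so this is a legitimate definition.) Each element of $\mathcal L_g$ is definable from ordinals and members of $\Gamma_g$, so $H_g\prec\mathcal L_g$. By (b) there are commuting elementary maps $H_g\to H_{g*h}$, sending each $A\in\Gamma_g$ to $A_h$.

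By reflection, choose a limit of Woodin cardinals $\lambda$ such that in every extension by a poset in $V_\lambda$, all ${<}\lambda$-universally Baire sets are universally Baire. Let $G\subseteq\Col(\omega,{<}\lambda)$ be generic. The direct limit of the models $H_{G\res\alpha}$, for $\alpha<\lambda$, embeds into $H_G$, so it is wellfounded. Its transitive collapse has the form $L_\beta(\mathrm{Hom}^*,\R^*)$, where $L(\mathrm{Hom}^*,\R^*)$ is the derived model at $\lambda$. The derived model satisfies $\AD^+$ by Woodin's theorem \cite[Theorem 0.1]{steel_free}. Hence so does the direct limit, and by elementarity so does every $\mathcal L_g$.

By (b), it now suffices to show in $V$ that each set of reals in $L(\Gamma,\R)$ is in $\Gamma$. If this fails, there is a counterexample $A$ in the elementary submodel $H_\emptyset$, and $A$ has a code $c\in H_\emptyset$. Then $(E_c,W_c)\in H_\emptyset$. By (b), its images under the maps $H_\emptyset\to H_g$ witness that it is generically absolute. So $A\in\Gamma$ by Theorem \ref{local}, a contradiction.
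\end{proof}

For subsets of $\omega_1$, no Woodin cardinals and no codes are needed.

\begin{thm}\label{omegaone}
Suppose there are infinitely many measurable cardinals. Then every generically absolute $Z\subseteq\omega_1$ is constructible from a real.
\end{thm}

\begin{proof}
Let $\lambda$ be the supremum of the first $\omega$ measurable cardinals. Apply Lemma \ref{stablelemma} with $B=E=Z$ and $F(a)=\{Z\cap a\}$, obtaining $N,\gamma,e$. In $N$, pick a normal measure $U$ on a cardinal $\nu$ with $\gamma<\nu<\lambda$. For $\xi<\omega_1$, let $i_\xi\colon\bar N\to P_\xi$ be the $\xi$-th iterate of $\bar N$ by $\pi_N(U)$.

Since $U$ is countably complete, there is an elementary $\rho\colon P_\xi\to V_\theta$ with $\rho\circ i_\xi=\pi_N^{-1}$. As in the proof of Theorem \ref{local}, the range of $\rho$ is an extension of $N$ which agrees with $N$ on $V_\gamma$. Hence
\[
i_\xi(\pi_N(e))=Z\cap i_\xi(\pi_N(\lambda)).
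\]
Also $i_\xi(\pi_N(\lambda))\ge\xi$. The whole iteration can be carried out in $L[z]$, where $z$ is a real coding $\bar N$ and $\pi_N(U)$. So $Z=\bigcup_{\xi<\omega_1}i_\xi(\pi_N(e))\in L[z]$.
\end{proof}

\begin{cor}
Suppose there are infinitely many measurable cardinals, and projective absoluteness holds for $\omega_1$-preserving forcing. Then every subset of $\omega_1$ which is projective in the codes is constructible from a real. In particular, it contains a club or is disjoint from one.
\end{cor}

\begin{proof}
Such a set is definable over $\langle\HC,\in\rangle$, so it is generically absolute. For the last sentence, use the sharp of the real.
\end{proof}

\section*{Open questions}

Assume a proper class of Woodin cardinals. Is every generically absolute set of reals with the property of Baire in all its continuous preimages universally Baire? In the proof of Theorem \ref{local}, the code serves to provide definably, for each name, countably many dense sets which suffice to decide membership. We do not know how to do without it.

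Does Theorem \ref{main} remain true if Definition \ref{ga} is restricted to forcing which preserves stationary subsets of $\omega_1$? Only the club shooting in Theorem \ref{reflection} leaves this class.

Finally, does projective absoluteness imply in $\ZFC$ that every projective set is universally Baire? Theorem \ref{reflection} and Lemma \ref{stablelemma} apply at every projective level without large cardinals, but our construction of trees does not.

\end{document}
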